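\documentclass{amsproc}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
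\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Superpotentials and the Abel-Jacobi map over number fields]{Superpotentials and the Abel-Jacobi Map for Quintic Threefolds over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quintic threefold in the Dwork pencil with algebraic parameter, for instance the Fermat quintic. We prove that the integrals of the holomorphic 3-form over chains bounded by algebraic curves span an infinite dimensional vector space over $\bQ$. In particular, the image of the complex Abel-Jacobi map of $X$ has infinite rank, a property which Clemens and Voisin established for very general members of a family. We obtain the same result for the mirror quintics, for the Fermat threefolds of degree at least five, for all products of a K3 surface and an elliptic curve over $\Qbar$, and for all non-simple abelian threefolds over $\Qbar$.
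\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the open B-model on a Calabi-Yau threefold $X$, the superpotential of a homologically trivial algebraic 1-cycle $Z$ is the integral of the holomorphic 3-form $\Omega$ over a 3-chain with boundary $Z$. It is a component of the Abel-Jacobi invariant of $Z$. The basic example is due to Morrison-Walcher \cite{MW}. They found a cycle on the mirror quintic whose superpotential is the series that counts holomorphic disks bounded by the real quintic \cite{Wa, PSW}. Aleshkin-Liu \cite{AL} identified this series with a period of an extended model, so that one superpotential and the four closed periods are governed by a single system of rank five. It is natural to ask whether finitely many extended periods can account for all the superpotentials on a given threefold.

For a very general threefold in a family the answer is no. Following Griffiths \cite{Gr}, Clemens \cite{Cl} proved that the image of the Abel-Jacobi map of a very general quintic has infinite rank. Voisin \cite{Vo00} extended this to the very general member of any complete family of non-rigid Calabi-Yau threefolds. These proofs deform $X$. They exclude a countable union of subvarieties of the moduli space, which could contain every point defined over $\Qbar$.

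Over $\Qbar$, there are a number of results on the Griffiths group of homologically trivial cycles modulo algebraic equivalence. Bloch \cite{Bl} found an element of infinite order. Schoen \cite{Sc} proved that the group has infinite rank for certain Kuga-Sato threefolds. See \cite{BDLP, Li} for generalizations, and Shnidman-Sweeting \cite{SS} for cubes of elliptic curves. In these works the cycles are distinguished by arithmetic means, such as the Galois action on \'{e}tale cohomology. This does not show that their complex Abel-Jacobi invariants are independent. Beilinson and Bloch conjecture that the Abel-Jacobi map is injective up to torsion over $\Qbar$, but the independence of given chain integrals is a problem in transcendental number theory.

In this paper we prove that the superpotentials span an infinite dimensional $\bQ$-vector space for \emph{every} smooth quintic
$$
x_1^5+x_2^5+x_3^5+x_4^5+x_5^5+\psi\, x_1x_2x_3x_4x_5=0,\qquad \psi\in\Qbar,
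$$
for the corresponding mirror quintic, and for similar hypersurfaces of every degree $d\geq 5$ (Theorem \ref{thm:quintic}). Thus the conclusion of Clemens' theorem holds for the Fermat quintic. To our knowledge it was not known for any quintic defined over $\Qbar$. We prove the same statement for every product of a K3 surface and an elliptic curve over $\Qbar$, and hence for the Borcea-Voisin threefolds built from them. It also holds for every threefold over $\Qbar$ with trivial canonical bundle and infinite fundamental group, other than the simple abelian threefolds (Theorem \ref{thm:product}).

Our cycles lie in special fibers of a fibration, close to a degenerate fiber, and their superpotentials are Eichler integrals. This idea is due to Schoen \cite{Sc}; see also \cite{BDLP, Li}. For the quintic we use the fibration of the mirror by K3 surfaces of Picard number 19, studied by Doran-Harder-Novoseltsev-Thompson \cite{DHNT}. The modular forms which appear are algebraic over the ring of classical modular forms, and may have branch points in the upper half plane.

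We treat their Eichler integrals by Siegel's method for $G$-functions, as developed by Bombieri \cite{Bo}, the Chudnovskys \cite{CC}, and Andr\'{e} \cite{An89, An96}. We evaluate at the points $n\tau_0$, whose $j$-invariants have degree about $n$ and height about $\log n$. Barr\'{e}-Sirieix, Diaz, Gramain, and Philibert \cite{BDGP} used these points in their proof of the Mahler-Manin conjecture. The large degree weakens Liouville's inequality. We recover the loss in the zero estimate, because a zero of the auxiliary function at one point produces zeros of a Wronskian at all the conjugate points.

We expect the same conclusion for every threefold with trivial canonical bundle, but we do not prove it. The method needs modular correspondences on the base of the fibration. It does not cover an arbitrary quintic over $\Qbar$, a simple abelian threefold, or a prescribed transcendental value of $\psi$.

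\subsection*{Outline}
In Section \ref{sec:AJ} we review chain integrals and state the main results. Section \ref{sec:forms} introduces algebraic cusp forms and their Eichler integrals. In Section \ref{sec:G} we prove that special values of these integrals are linearly independent. We apply this to K3 fibrations and the quintic in Section \ref{sec:K3}, and to products in Section \ref{sec:products}.

\section{Superpotentials and the Abel-Jacobi map}\label{sec:AJ}

\subsection{Chain integrals}
We regard $\Qbar$ as a subfield of $\bC$, and write $\ii=\sqrt{-1}$. Let $X$ be a smooth complex projective threefold with a holomorphic 3-form $\Omega$. Define
$$
\cW(X,\Omega):=\mathrm{span}_\bQ\Big\{\int_\Gamma\Omega \;:\; \Gamma \text{ is a 3-chain and } \partial\Gamma \text{ is an algebraic 1-cycle}\Big\}\subset\bC.
$$
It contains the finite dimensional space $\cP(X,\Omega)$ spanned by the periods of $\Omega$. The Abel-Jacobi map takes values in $J(X)=F^2H^3(X;\bC)^\vee/H_3(X;\bZ)$. Evaluating at $\Omega$ gives a homomorphism
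$$
\AJ_\Omega:\CH_1(X)_{\hom}\otimes\bQ\longrightarrow \bC/\cP(X,\Omega)
$$
with image $\cW(X,\Omega)/\cP(X,\Omega)$. It vanishes on algebraically trivial cycles \cite[Chapter 12]{Vo02}. Therefore, if $\dim_\bQ\cW(X,\Omega)=\infty$, then the image of the Abel-Jacobi map has infinite rank, even modulo the image of the algebraically trivial cycles.

\begin{lemma}\label{lem:dominant}
If $g:X'\dashrightarrow X$ is a dominant rational map of smooth projective threefolds, then $\cW(X',g^*\Omega)=\cW(X,\Omega)$.
\end{lemma}

\begin{proof}
By resolving the graph, we may assume that $g$ is a morphism. Since $g_*g^*=\deg g$, the map $g_*$ is surjective on $H_3(-;\bQ)$ and on $\CH_1(-)_{\hom}\otimes\bQ$. So the two spaces of periods agree, and the lemma follows from $\AJ_{g^*\Omega}=\AJ_\Omega\circ g_*$.
\end{proof}

\subsection{Main results}
For $d\geq 5$ and $\psi\in\bC$, let $X_{d,\psi}\subset\bP^4$ be the hypersurface
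\begin{equation}\label{eq:pencil}
F:=x_1^d+\cdots+x_5^d+\psi\,x_1x_2x_3x_4x_5^{d-4}=0.
\end{equation}
When it is smooth, it carries the holomorphic 3-form given in the chart $x_5=1$ by
$$
\Omega=\mathrm{Res}\,\frac{\dd x_1\wedge\dd x_2\wedge\dd x_3\wedge\dd x_4}{F}.
$$
The group $H_d=\{\zeta\in(\mu_d)^4:\zeta_1\zeta_2\zeta_3\zeta_4=1\}$ acts on $x_1,\ldots,x_4$ and preserves $F$ and $\Omega$. Let $\cQ_{d,\psi}$ be a smooth projective model of $X_{d,\psi}/H_d$. The form $\Omega$ descends to a holomorphic form on it. For $d=5$, this threefold is the mirror quintic.

\begin{theorem}[infinite rank for quintic threefolds]\label{thm:quintic}
Let $d\geq5$ and $\psi\in\Qbar$, and suppose that $X_{d,\psi}$ is smooth. Then
$$
\dim_\bQ\cW(X_{d,\psi},\Omega)=\dim_\bQ\cW(\cQ_{d,\psi},\Omega)=\infty.
$$
\end{theorem}

\begin{theorem}[infinite rank for products and their quotients]\label{thm:product}
Let $X$ be a smooth projective threefold over $\Qbar$ with a nowhere vanishing holomorphic 3-form $\Omega$. Then $\dim_\bQ\cW(X,\Omega)=\infty$ in each of the following cases.
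\begin{enumerate}
\item There is a dominant rational map $S\times E\dashrightarrow X$, where $S$ is a K3 surface and $E$ is an elliptic curve, both defined over $\Qbar$.
\item The fundamental group of $X$ is infinite, and $X$ is not a simple abelian threefold.
\end{enumerate}
\end{theorem}

\subsection{Curves in fibers}
Let $\pi:X\to B$ be a morphism onto a smooth curve, with connected fibers, which is smooth over a dense Zariski open subset $B^\circ$. Let $T$ be a local subsystem of $\{H_2(X_t;\bQ)\}_{t\in B^\circ}$ with no nonzero coinvariants. Let $U\to B^\circ$ be a holomorphic map from a half plane, and fix $\tau_1\in U$. Integration along the fibers attaches to each flat section $\gamma$ of $T$ over $U$ a holomorphic 1-form $\int_\gamma\Omega$ on $U$.

\begin{lemma}\label{lem:tube}
There is a finite dimensional $\bQ$-subspace $\cC\subset\bC$ with the following property. If $\gamma$ is a Hodge class on the fiber over $\tau_*\in U$, then
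$$
\int_{\tau_1}^{\tau_*}\int_\gamma\Omega\ \in\ \cW(X,\Omega)+\cC.
$$
\end{lemma}

\begin{proof}
The map $T\to H_2(X;\bQ)$ factors through the coinvariants, so it is zero. Represent a basis of $T$ by cycles on the fiber over $\tau_1$, and choose rational 3-chains in $X$ which they bound. Let $\cC$ be the span of the integrals of $\Omega$ over these chains.

Transporting $\gamma$ from $\tau_1$ to $\tau_*$ sweeps out a 3-chain, and the displayed number is the integral of $\Omega$ over it, up to sign. By the Lefschetz theorem on $(1,1)$-classes, $\gamma$ is homologous inside the fiber over $\tau_*$ to a $\bQ$-divisor $Z$. The form $\Omega$ vanishes on this fiber. Adding the three chains gives a rational chain with boundary $Z$, and the lemma follows.
\end{proof}

\section{Algebraic cusp forms}\label{sec:forms}

\subsection{The hypergeometric equation}
Let $\bH$ be the upper half plane, $q=\exp(2\pi\ii\tau)$, and $\theta=q\frac{\dd}{\dd q}$. Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, let $\Delta$ be the discriminant, and let $j=E_4^3/\Delta$. For $\im\tau\gg0$ put
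$$
\varpi:=E_4^{1/4}={}_2F_1\Big(\frac1{12},\frac5{12};1;\frac{1728}{j}\Big).
$$
Then $\cV:=\bC\,\tau\varpi\oplus\bC\,\varpi$ is the space of solutions of an irreducible second order equation over $\bQ(j)$. Its monodromy matrices in this basis are elements of $\SL_2(\bZ)$ multiplied by fourth roots of unity, and they map onto $\mathrm{PSL}_2(\bZ)$. In particular $|\varpi|^2\im\tau$ is single valued. We have
\begin{equation}\label{eq:thetaj}
\theta j=-j\,\frac{E_6}{E_4}=-j\,(1-1728/j)^{1/2}\,\varpi^2,\qquad \theta E_4=\frac{E_2E_4-E_6}{3}.
\end{equation}

\subsection{Definition and first properties}
Fix an integer $w\geq1$.

\begin{definition}\label{def:cusp}
An \emph{algebraic cusp form} of weight $w+2$ is a holomorphic function $f$ on a half plane $\im\tau\gg0$ which satisfies two conditions.
\begin{enumerate}
\item (algebraicity) The function $f/\varpi^{w+2}$ is algebraic over $\Qbar(j)$.
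\item (finite norm) On a compact connected Riemann surface $Y$ where $j$ and $f/\varpi^{w+2}$ are meromorphic,
$$
\int_Y|f|^2(\im\tau)^w\,|\dd\tau\wedge\dd\bar\tau|<\infty.
$$
\end{enumerate}
\end{definition}

The integrand is single valued outside a finite subset of $Y$, and condition (2) does not depend on the choice of $Y$. So the algebraic cusp forms of weight $w+2$ form a vector space over $\Qbar$.

Near a point of $Y$ with $j=\infty$, a change of basis by $\SL_2(\bZ)$ makes $\im\tau\to\infty$ and $|\varpi|\to1$. Condition (2) then shows that $f/\varpi^{w+2}$ vanishes at this point. In particular, $f$ is a convergent Puiseux series in $1/j$ with positive exponents and with coefficients in a number field.

\begin{lemma}\label{lem:hecke}
If $f\neq0$ is an algebraic cusp form of weight $w+2$, then so are the functions $f(l\tau)$ for $l=1,2,\ldots$, and they are linearly independent.
\end{lemma}

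\begin{proof}
The functions $j(l\tau)$ and $E_4(l\tau)/E_4(\tau)$ are algebraic over $\bQ(j)$, which gives (1). On a suitable compact Riemann surface $Y'$, the substitution $\tau\mapsto l\tau$ defines a finite map $Y'\to Y$. The integrand for $f(l\tau)$ is $l^{-w-2}$ times the pullback of the integrand for $f$, which gives (2). The leading exponents of the $f(l\tau)$ in $q$ are distinct.
\end{proof}

\subsection{Eichler integrals}
Fix integers $a\geq1$ and $b\geq0$ with $a+b=w$. For $\im\tau_*\gg0$ define
$$
I_f(\tau_*):=\int_{\ii\infty}^{\tau_*}f(\tau)\,(\tau-\tau_*)^a(\tau-\bar\tau_*)^b\,\dd\tau.
$$
We will use $(a,b)=(1,1)$ for the quintic and $(a,b)=(1,0)$ for products.

\begin{proposition}[linear independence]\label{prop:main}
Let $\tau_0\in\bH$ satisfy $j(\tau_0)\in\Qbar$. If $b>0$, assume that $\tau_0$ is imaginary quadratic. Let $f_1,\ldots,f_s$ be algebraic cusp forms of weight $w+2$ which are linearly independent over $\bQ$. Then for every sufficiently large integer $n$, the numbers $I_{f_1}(n\tau_0),\ldots,I_{f_s}(n\tau_0)$ are linearly independent over $\bQ$.
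\end{proposition}

We prove this in Section \ref{sec:G}.

\begin{corollary}\label{cor:span}
Let $\tau_0$ be as above, and let $f\neq0$ be an algebraic cusp form of weight $w+2$. For any sufficiently large $n_0$, the numbers $I_f(n\tau_0)$ with $n\geq n_0$ span an infinite dimensional $\bQ$-vector space.
\end{corollary}

\begin{proof}
Put $f_l(\tau)=f(l\tau)$, so that $I_f(ln\tau_0)=l^{w+1}I_{f_l}(n\tau_0)$. Apply Lemma \ref{lem:hecke} and Proposition \ref{prop:main} to $f_1,\ldots,f_s$, with $s$ arbitrary.
\end{proof}

\subsection{Functional independence}
Fix a positive integer $e$, and let $x=j^{-1/e}=q^{1/e}(1+O(q))$. A prime denotes $\dd/\dd x$, and a dot denotes $x\,\dd/\dd x$. By \eqref{eq:thetaj}, an algebraic cusp form $f$ determines an algebraic function $\varphi$ of $x$ through
\begin{equation}\label{eq:phi}
f\,\dd\log q=\varphi\,\varpi^w\,\dd x.
\end{equation}
Introduce variables $Y_1,\dot Y_1$ of bidegree $(1,0)$, variables $Y_2,\dot Y_2$ of bidegree $(0,1)$, and a variable $Z$ of bidegree $(a,b)$.

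\begin{lemma}\label{lem:functional}
Suppose that $f\neq0$. Let $y_1,y_2$ be a basis of $\cV$, and let $G$ be a primitive of $\varphi\,y_1^ay_2^b\,\dd x$. If $P\in\bC[x][Y_1,\dot Y_1,Y_2,\dot Y_2,Z]$ is nonzero and bihomogeneous, then the function $P(x;y_1,\dot y_1,y_2,\dot y_2,G)$ is not identically zero.
\end{lemma}

\begin{proof}
Choose $Y$ so that $x$ and $\varphi$ are meromorphic on it, and let $Y^\circ$ be the complement of a sufficiently large finite set. After passing to a finite cover, $\pi_1(Y^\circ)$ acts on $\cV$ through a subgroup of finite index in $\SL_2(\bZ)$.

For $\lambda\in\Sym^w\cV$, viewed as a function, choose a primitive $W_\lambda$ of $\varphi\lambda\,\dd x$ which depends linearly on $\lambda$. Monodromy preserves $\cU=\bC\oplus\{W_\lambda\}$. Let
$$
\cG\subset\SL(\cV)\ltimes(\Sym^w\cV)^\vee
$$
be the Zariski closure of its action on $\cV\oplus\cU$. The group $\cG$ maps onto $\SL(\cV)$. The kernel is a subrepresentation of the irreducible representation $(\Sym^w\cV)^\vee$.

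Suppose that the kernel is zero. Then $\cG$ is reductive, so we may choose the primitives so that $\lambda\mapsto W_\lambda$ commutes with monodromy. Write $\varpi_1=\tau\varpi$ and $\varpi_0=\varpi$, and put
$$
\Psi:=\sum_{r=0}^w\binom wr(-\varpi_1)^{w-r}\varpi_0^{r}\,W_{\varpi_1^r\varpi_0^{w-r}},\qquad u:=\Psi/\varpi^w.
$$
The expression $\Psi$ is unchanged when $(\varpi_1,\varpi_0)$ is replaced by its transform under $\SL_2$. Hence $\Psi$ is single valued on $Y^\circ$, and so is
$$
\Phi:=\Psi^{12}j^{-w}=u^{12}\Delta^w.
$$
Note that $\dd W_{\varpi_1^r\varpi_0^{w-r}}=2\pi\ii\,f\tau^r\,\dd\tau$.

Consider a puncture where $j$ is finite. After a ramified change of the local coordinate, $\tau$ is holomorphic with values in $\bH$. The form $f\,\dd\tau$ is then meromorphic and square integrable, hence holomorphic. So $\Phi$ is bounded there.

At a puncture where $j=\infty$, change the basis so that $\im\tau\to\infty$. Then $f$ is bounded, so $u=O(|\tau|^{w+1})$ on vertical strips, and $\Phi$ tends to zero.

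Thus $\Phi$ is a holomorphic function on $Y$ with a zero, and $u=0$. But the $(w+1)$-st derivative of $u$ with respect to $\tau$ is $(-1)^ww!\,2\pi\ii\,f$. This is a contradiction.

So $\cG$ is the whole semidirect product. A relation $P(x;y_1,\dot y_1,y_2,\dot y_2,G)=0$ is preserved by monodromy, and therefore by $\cG$. At a general value of $x$, the orbit of $(y_1,\dot y_1,y_2,\dot y_2,G)$ under $\cG$ is a hypersurface
$$
Y_1\dot Y_2-Y_2\dot Y_1=\text{nonzero constant}
$$
in $\bC^5$. A bihomogeneous polynomial which vanishes on it also vanishes on its rescalings, and hence is zero.
\end{proof}

\section{$G$-functions and special values}\label{sec:G}

\subsection{Heights of power series}
Let $h$ be the absolute logarithmic Weil height. For a finite family $\cA$ of power series with coefficients in a number field, let $h_t(\cA)$ be the height of the projective point formed by $1$ and all the coefficients of index at most $t$.

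A series has \emph{finite size} if $h_t=O(t)$. It is a \emph{$G$-function} if, in addition, it satisfies a linear differential equation over $\Qbar(x)$. Algebraic power series and the hypergeometric series $\varpi$ are $G$-functions. Finite size is preserved by sums, products, derivatives, and primitives; for primitives one uses $\log\mathrm{lcm}(1,\ldots,t)\leq2t$. See \cite[Chapter I]{An89} for these facts and for the next lemma.

Let $\cA^{r}$ be the family of all products of at most $r$ members of $\cA$.

\begin{lemma}\label{lem:products}
We have $h_t(\cA^r)\leq\sum_{l=1}^r h_{\lfloor t/l\rfloor}(\cA)+r\log(t+1)$.
\end{lemma}

\begin{proof}
A coefficient of index at most $t$ in such a product is a sum of at most $(t+1)^r$ terms. Each term is a product of coefficients whose indices have sum at most $t$. The $l$-th largest of these indices is at most $t/l$. Estimate at each place and sum over the places.
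\end{proof}

\begin{lemma}\label{lem:galochkin}
Consider the minimal differential equation of a $G$-function. There is a constant $c$ with the following property. Let $\alpha\in\Qbar$ be a nonsingular point, and let $y$ be a solution at $\alpha$ with algebraic initial values. As a power series in $x-\alpha$, it satisfies
$$
h_t(y)\leq c\,(h(\alpha)+1)\,t+O(1),
$$
where $O(1)$ may depend on $\alpha$ and $y$ but not on $t$.
\end{lemma}

\begin{proof}
Write the equation as a system $\mathbf y'=A\mathbf y$, so that $\mathbf y^{(l)}=A_l\mathbf y$. Let the polynomial $p$ be the least common denominator of $A$, and put $B_l=p^lA_l/l!$. The recursion
$$
(l+1)B_{l+1}=pB_l'-lp'B_l+B_l\,pA
$$
shows that $B_l$ is a polynomial matrix of degree at most $cl$. It also shows that all conjugates of its coefficients are bounded by $\exp(cl)$.

The theorem of the Chudnovskys \cite{CC} states that the minimal equation of a $G$-function satisfies Galochkin's condition; see \cite[Chapter VI]{An89} or \cite[Chapter VIII]{DGS}. This means that the coefficients of $B_0,\ldots,B_t$ have a common denominator at most $\exp(ct)$. Now estimate $\mathbf y^{(l)}(\alpha)/l!=p(\alpha)^{-l}B_l(\alpha)\mathbf y(\alpha)$ at each place, and sum over the places.
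\end{proof}

We use two further standard facts.
\begin{itemize}
\item (Liouville's inequality) A nonzero element $\xi$ of a subfield of $\bC$ of degree $\delta$ over $\bQ$ satisfies $\log|\xi|\geq-\delta\,h(\xi)$.
\item (Siegel's lemma \cite[Theorem 2.9.19]{BG}) Consider $A$ homogeneous linear equations over a number field $K$, each of height at most $\mathfrak h$, in $D\geq2[K:\bQ]A$ unknowns. There is a nonzero solution in $\bZ^D$ whose entries are bounded by $H$, where
$$
\log H\leq\frac{2[K:\bQ]A}{D}\,(\mathfrak h+\log D).
$$
\end{itemize}

\subsection{The point $n\tau_0$}\label{sec:setup}
We now begin the proof of Proposition \ref{prop:main}. Let $\varphi_1,\ldots,\varphi_s$ correspond to $f_1,\ldots,f_s$ under \eqref{eq:phi}. Choose $e$ and a number field $K$ so that all $f_l$ and $\varphi_l$ lie in $K[\![x]\!]$. Let $C$ be the smooth projective curve over $K$ with function field
$$
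K(C)=K(x,\varphi_1,\ldots,\varphi_s)\subset K(\!(x)\!).
$$

For a series $g$ without constant term, put $\theta^{-1}g=\int_0^x g\cdot e\,(E_4/E_6)\,\dd x/x$. The function $E_4/E_6$ is a convergent series in $1/j$ with integer coefficients. So every member of the family
$$
\cA:=\big\{\varpi,\ \dot\varpi,\ e\varpi E_4/E_6\big\}\cup\big\{\theta^{-r}f_l:1\leq r\leq w+1,\ 1\leq l\leq s\big\}\subset K[\![x]\!]
$$
has finite size.

Fix $r_0\in(0,1)$ so small that these series and the $\varphi_l$ converge on a neighborhood of the disk $|x|\leq r_0$. We also require that the equations for $\varpi$ and the $\varphi_l$ have no singular point in this disk other than $0$. The $\varphi_l$ define a section of $x:C(\bC)\to\bP^1$ over the disk.

Let $n$ be large, and put $\tau_*=n\tau_0$ and $\alpha=x(\tau_*)$. Then $\alpha$ is algebraic and $0<2|\alpha|\leq r_0$. Let $z\in C(\Qbar)$ be the point of the section above $\alpha$, and let $K_z\subset\bC$ be its field of definition over $K$. Put
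$$
\delta=[K_z:\bQ],\qquad \eta=h(\alpha)+1,\qquad \Lambda=-\log|\alpha|.
$$
From now on, $c$ denotes a positive constant which may change from line to line, and which depends only on $f_1,\ldots,f_s,\tau_0,a,b$. We have
\begin{equation}\label{eq:sizes}
\delta\leq c\,n\log n,\qquad \eta\leq c\log n,\qquad n/c\leq\Lambda\leq\delta\eta.
\end{equation}
The first bound holds because the $n$-th modular polynomial has degree at most $n(1+\log n)$. For the second, an isogeny of degree $n$ changes the stable Faltings height $h_F$ by at most $\frac12\log n$ \cite{Fa}, and
$$
|h(j)-12h_F|\leq6\log(1+h(j))+O(1)
$$
with an absolute implied constant \cite{Si}. The bounds for $\Lambda$ follow from $x\sim q^{1/e}$ and Liouville's inequality.

Near $\alpha$, define
$$
u_1=2\pi\ii(\tau-\tau_*),\quad u_2=2\pi\ii(\tau-\bar\tau_*),\quad y_1=u_1\varpi,\quad y_2=u_2\varpi.
$$
These functions are holomorphic on the disk $|x-\alpha|\leq|\alpha|/2$, and $y_1,y_2$ form a basis of $\cV$.

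\begin{lemma}\label{lem:initial}
There is $\nu_1\in\bC^*$ such that $\nu_1y_1\in\bQ(\alpha)[\![x-\alpha]\!]$. If $\tau_0$ is imaginary quadratic, there is also $\nu_2\in\bC^*$ such that $\nu_2y_2\in\bQ(\alpha)[\![x-\alpha]\!]$.
\end{lemma}

\begin{proof}
Both functions solve a second order equation over $\bQ(x)$ which is nonsingular at $\alpha$. Since $y_1(\alpha)=0$, we may take $\nu_1=1/y_1'(\alpha)$.

Put $E_2^*=E_2-3/(\pi\im\tau)$. From \eqref{eq:thetaj} and $u_2(\alpha)=-4\pi\im\tau_*$ we obtain
$$
\frac{\dot y_2(\alpha)}{y_2(\alpha)}=\frac{e}{12}\Big(\frac{E_2^*E_4}{E_6}(\tau_*)-1\Big).
$$
At an imaginary quadratic point $\tau_*$ with $E_6(\tau_*)\neq0$, the value of $E_2^*E_4/E_6$ lies in $\bQ(j(\tau_*))$ \cite[Appendix I]{Ma}. So we may take $\nu_2=1/y_2(\alpha)$.
\end{proof}

\subsection{The auxiliary function}
Suppose that $I_f(\tau_*)=0$ for some nonzero integer linear combination $f$ of $f_1,\ldots,f_s$. We will bound $n$ independently of $f$. Let $\varphi$ correspond to $f$, and put
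$$
G=\int_{\ii\infty}^{\tau}f\,u_1^au_2^b\,\dd\log q.
$$
Then
\begin{equation}\label{eq:G}
G'=\varphi\,y_1^ay_2^b,\qquad G(\alpha)=(2\pi\ii)^{w+1}I_f(\tau_*)=0.
\end{equation}

Let $L\geq2$ be an integer. Let $\cM$ be the set of monomials of bidegree $(aL,bL)$ in $Y_1,\dot Y_1,Y_2,\dot Y_2,Z$. Each has at most $wL$ factors. If $b=0$, then $Y_2$ and $\dot Y_2$ do not occur. Put
\begin{equation}\label{eq:count}
\rho:=(aL+1)(bL+1),\qquad k:=|\cM|=\sum_{l=0}^L(al+1)(bl+1)\geq\frac{\rho L}{8}.
\end{equation}
Let $\kappa\geq2[K:\bQ]\rho$ be an integer. For a large integer $m$, set
$$
M=km,\qquad N=\kappa m.
$$
We will let $m\to\infty$ with all the other data fixed. \emph{The constants implied by $O(\cdot)$ may depend on $n,f,L,\kappa$, but not on $m$.} In particular, the integer coefficients of $f$ affect only these constants.

Differentiation and integration by parts give
$$
\dot y_l=u_l\dot\varpi+e\varpi\frac{E_4}{E_6}\quad(l=1,2),\qquad
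G=\sum_{r=0}^w(-1)^r\big(\partial_{u_1}+\partial_{u_2}\big)^r(u_1^au_2^b)\cdot\theta^{-r-1}f.
$$
Consider a polynomial $P=\sum_{\mu\in\cM}p_\mu(x)\,\mu$, where $p_\mu\in\bZ[x]$ has degree less than $N$. Substituting the formulas above, we obtain
$$
R:=P(x;y_1,\dot y_1,y_2,\dot y_2,G)=\sum_{r_1=0}^{aL}\sum_{r_2=0}^{bL}u_1^{r_1}u_2^{r_2}\,R_{r_1,r_2}(x).
$$
Here $R_{r_1,r_2}=\sum_\mu p_\mu S_{\mu,r_1,r_2}$. Each $S_{\mu,r_1,r_2}$ is an integer linear combination of members of $\cA^{wL}$, and is independent of $m$.

We require that all the series $R_{r_1,r_2}$ be divisible by $x^M$. This is a system of $\rho M$ linear equations over $K$ in $kN=\kappa M$ unknowns. By Lemma \ref{lem:products}, each equation has height at most $cM\log L+O(\log m)$. Siegel's lemma gives a solution $P\neq0$ whose coefficients are bounded by $H$, where
\begin{equation}\label{eq:H}
\log H\leq c\,\frac{\rho}{\kappa}\,M\log L+O(\log m).
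\end{equation}
By Lemma \ref{lem:functional}, $R$ is not identically zero. Let $t$ be its order of vanishing at $\alpha$.

\subsection{The zero estimate}
The next lemma is a form of Shidlovsky's lemma; compare Bertrand-Beukers \cite{BB}. The factor $\delta$ on the left is essential for us.

\begin{lemma}\label{lem:zero}
We have $\delta\,t\leq c\,\kappa M+O(1)$.
\end{lemma}

\begin{proof}
The equation for $\cV$ and the rule $\partial Z=\varphi Y_1^aY_2^b$ extend $\dd/\dd x$ to a derivation $\partial$ of $K(C)[Y_1,\dot Y_1,Y_2,\dot Y_2,Z]$. It preserves bidegrees, so it acts on the $K(C)$-vector space with basis $\cM$.

Let $r\leq k$ be maximal such that $P,\partial P,\ldots,\partial^{r-1}P$ are linearly independent over $K(C)$. Their span is stable under $\partial$. Let $D\in K(C)$ be a nonzero $r\times r$ minor of their matrix of coordinates.

The entries of this matrix have poles bounded by $N(x)_\infty+\Sigma$, where $(x)_\infty$ is the polar divisor of $x$ and $\Sigma$ is an effective divisor independent of $m$. Hence
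\begin{equation}\label{eq:degD}
\deg D\leq kN\deg x+O(1)=\kappa M\deg x+O(1).
\end{equation}

Let $\cO$ be the ring of holomorphic germs at $z$, with uniformizer $x-\alpha$. The operator $\partial$ preserves the free module $\cO^{\cM}$. Let $\cN\subset\cO^{\cM}$ be the saturation of the submodule generated by $P,\ldots,\partial^{r-1}P$. It is a direct summand of rank $r$, and it is stable under $\partial$.

Substitution of $(y_1,\dot y_1,y_2,\dot y_2,G)$ is an $\cO$-linear map $\mathrm{ev}:\cN\to\cO$ which commutes with differentiation. Its image contains $R\neq0$. A nonzero ideal of $\cO$ which is stable under differentiation is $\cO$ itself. So $\cN$ has a basis on which $\mathrm{ev}$ takes the values $1,0,\ldots,0$.

In this basis, the first coordinates of $P,\ldots,\partial^{r-1}P$ are $R,R',\ldots,R^{(r-1)}$. Therefore $P\wedge\cdots\wedge\partial^{r-1}P$ vanishes at $z$ to order at least $t-r+1$, and so does $D$. Since $D$ is defined over $K$, it vanishes to the same order at each of the $[K_z:K]$ conjugates of $z$. Thus $[K_z:K](t-k)\leq\deg D$, and the lemma follows from \eqref{eq:degD}.
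\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Let $\cB$ consist of the expansions in $x-\alpha$ of
$$
\nu_1y_1,\quad\nu_1\dot y_1,\quad\nu_2y_2,\quad\nu_2\dot y_2,\quad\nu_1^a\nu_2^b\,G.
$$
If $b=0$, we omit the third and fourth series and put $\nu_2=1$. By \eqref{eq:G},
$$
\nu_1^a\nu_2^b\,G=\int_\alpha^x\varphi\,(\nu_1y_1)^a(\nu_2y_2)^b\,\dd x.
$$
So all the series in $\cB$ have coefficients in $K_z$. This is the only place where we use $I_f(\tau_*)=0$.

Apply Lemma \ref{lem:galochkin} to the equations of $\varpi,\varphi_1,\ldots,\varphi_s$, and then take the required derivatives, products, and primitive. This gives $h_l(\cB)\leq c\,\eta\,l+O(1)$ for all $l\geq0$.

Now consider the number
$$
\xi:=(\nu_1^a\nu_2^b)^L\,\frac{R^{(t)}(\alpha)}{t!}\in K_z^*.
$$
It is a coefficient of the series obtained by substituting $\cB$ into $P$. The expansions of $1,x,\ldots,x^{N-1}$ at $\alpha$ have joint height at most $N\eta$. Also $t=O(m)$ by Lemma \ref{lem:zero}. Hence Lemma \ref{lem:products} gives
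\begin{equation}\label{eq:height}
h(\xi)\leq\log H+N\eta+c\,\eta\,t\log L+O(\log m).
\end{equation}

On the other hand, each $R_{r_1,r_2}$ is $O(NH)$ on the disk $|x|\leq r_0$, and is divisible by $x^M$. By the Schwarz lemma, $R$ is $O\big(NH(2|\alpha|/r_0)^M\big)$ on the disk $|x-\alpha|\leq|\alpha|/2$. Cauchy's inequality on this disk gives
\begin{equation}\label{eq:small}
\log|\xi|\leq\log H-M(\Lambda-c)+t(\Lambda+1)+O(\log m).
\end{equation}

We combine \eqref{eq:height} and \eqref{eq:small} with Liouville's inequality and $\Lambda\leq\delta\eta$. The result is
$$
M\Lambda\leq cM+2\delta\log H+\delta\eta N+c\,\delta t\,\eta\log L+O(\log m).
$$
Insert \eqref{eq:H} and Lemma \ref{lem:zero}, divide by $M$, and let $m\to\infty$. We obtain
\begin{equation}\label{eq:final}
\Lambda\leq c\Big(1+\frac{\delta\rho\log L}{\kappa}+\frac{\delta\eta\kappa}{k}+\kappa\,\eta\log L\Big),
\end{equation}
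where $c$ does not depend on $n,f,L,\kappa$.

Finally, put $\ell=\lceil\log n\rceil$, and choose
$$
L=\ell^6,\qquad\kappa=\rho\,\ell^3.
$$
For large $n$ we have $\kappa\geq2[K:\bQ]\rho$, as required. By \eqref{eq:sizes} and \eqref{eq:count}, the inequality \eqref{eq:final} implies
$$
n\leq c\Big(1+\frac{n\log\ell}{\ell^2}+\frac{n}{\ell}+\ell^{16}\log\ell\Big).
$$
This is false for all sufficiently large $n$. The proposition follows. \qed

\section{K3 fibrations and quintic threefolds}\label{sec:K3}

\subsection{Fibrations of Picard number 19}

\begin{theorem}[infinite rank for K3 fibrations]\label{thm:K3}
Let $\pi:X\to B$ be a morphism from a smooth projective threefold onto a smooth curve, and let $\Omega\neq0$ be a holomorphic 3-form on $X$, all defined over $\Qbar$. Suppose that the very general fiber is birational to a K3 surface of Picard number $19$. Let $T$ be the rank three local system of transcendental classes. If $T$ has local monodromy of infinite order at some point $b_0\in B$, then $\dim_\bQ\cW(X,\Omega)=\infty$.
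\end{theorem}

\begin{proof}
By Lemma \ref{lem:dominant}, we may replace $B$ by a finite cover defined over $\Qbar$, and $X$ by a smooth model of the base change. So we may assume that the local monodromy at $b_0$ is unipotent and nontrivial.

\emph{Step 1: the period map.} The intersection form on $T$ is isotropic over $\bQ$, because it has a nontrivial unipotent isometry. It is therefore a multiple of the discriminant form on rational polynomials of degree at most two. Write $\gamma\mapsto p_\gamma$ for this identification on the universal cover of $B^\circ$.

The holomorphic 2-form of a fiber is an isotropic linear functional on $T\otimes\bC$. Hence it is proportional to $\gamma\mapsto p_\gamma(\tau)$ for a point $\tau\in\bP^1(\bC)$. By the Hodge-Riemann relations $\tau$ is not real, and we may assume that $\tau\in\bH$.

The monodromy group preserves a lattice, and $\mathrm{SO}(T)=\mathrm{PGL}_2$. After a further finite cover it is therefore contained in the image of the congruence subgroup $\Gamma(4)$. The resulting map $B^\circ\to\Gamma(4)\backslash\bH$ extends to the compactifications by the big Picard theorem. So $j(\tau)$ is a rational function on $B$.

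After acting by $\SL_2(\bZ)$, the local monodromy at $b_0$ is $\tau\mapsto\tau+e$ with $e>0$, and $q^{1/e}$ is a local coordinate at $b_0$. Thus a half plane $U=\{\im\tau\gg0\}$ covers a punctured neighborhood of $b_0$. In particular $j$ is not constant. The monodromy group then has finite index in $\Gamma(4)$, so $T$ has no nonzero coinvariants.

Let $\gamma_n$ be the class with $p_{\gamma_n}=\tau^2+n^2$. It is a Hodge class on the fiber over $\tau=n\ii$.

\emph{Step 2: fields of definition.} The points of $B^\circ$ where the Picard number jumps form a countable set which is stable under $\mathrm{Aut}(\bC/\Qbar)$. So they are algebraic. They include the infinitely many points $\tau=n\ii$, where $j$ takes algebraic values. Hence $j\in\Qbar(B)$.

Write $\Omega=\omega\wedge\dd j$, where $\omega$ is a family of 2-forms defined over $\Qbar$. Then
$$
\int_\gamma\omega=v\,\varpi^2\,p_\gamma(\tau)
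$$
for a multivalued function $v\neq0$. Monodromy acts in the same way on $T$ and on the functions $\varpi^2p_\gamma(\tau)$, up to sign. So $v^2$ is single valued.

The periods of $\omega$ span the solutions of a third order Picard-Fuchs equation over $\Qbar(B)$. The functions $\varpi^2p_\gamma(\tau)$ span the solutions of a third order equation over $\bQ(j)$. Both equations have regular singularities, and the ratio of their Wronskians is $v^3$. Hence $\dd v/v$ is a rational 1-form over $\Qbar$ with at most simple poles. It follows that $v^2$ is a constant multiple of an element of $\Qbar(B)$.

\emph{Step 3: the cusp form.} By Step 2 and \eqref{eq:thetaj}, on $U$ we have
$$
\int_\gamma\Omega=C_0\,f(\tau)\,p_\gamma(\tau)\,\dd\tau,
$$
where $C_0\in\bC^*$, and $f/\varpi^4$ is nonzero and algebraic over $\Qbar(j)$.

The integral of $\omega\wedge\bar\omega$ over a fiber is a nonzero constant times $|v\varpi^2|^2(\im\tau)^2$. So the integral in Definition \ref{def:cusp} is a constant multiple of $\int_X\Omega\wedge\bar\Omega$, which is finite. Thus $f$ is an algebraic cusp form of weight four.

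Take $(a,b)=(1,1)$ and apply Lemma \ref{lem:tube} to $\gamma_n$. We get
$$
C_0\,I_f(n\ii)-C_0\int_{\ii\infty}^{\tau_1}f(\tau)(\tau^2+n^2)\,\dd\tau\ \in\ \cW(X,\Omega)+\cC.
$$
As $n$ varies, the second term stays in a $\bQ$-vector space of dimension at most two. The theorem now follows from Corollary \ref{cor:span} with $\tau_0=\ii$.
\end{proof}

\subsection{The quintic and its mirror}

\begin{proof}[Proof of Theorem \ref{thm:quintic}]
In the chart $x_5=1$, the $H_d$-invariant functions are generated by $z_l=x_l^d$ for $1\leq l\leq4$ and by $\sigma=x_1x_2x_3x_4$. So $\cQ_{d,\psi}$ is birational to the threefold
$$
z_1+z_2+z_3+z_4+1+\psi\sigma=0,\qquad z_1z_2z_3z_4=\sigma^d.
$$
We may choose the model over $\Qbar$ so that $\sigma$ is a morphism to $\bP^1$. After dividing each $z_l$ by $-(1+\psi\sigma)$, its general fiber is birational to the surface
$$
z_1+z_2+z_3+z_4=1,\qquad z_1z_2z_3z_4=\lambda,\qquad\text{where }\lambda=\frac{\sigma^d}{(1+\psi\sigma)^4}.
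$$

This is the mirror quartic family; see \cite[Section 8]{Do} and \cite{DHNT}. For very general $\lambda$ the surface is birational to a K3 surface of Picard number $19$. Its Picard-Fuchs equation is the hypergeometric equation of ${}_3F_2(\frac14,\frac12,\frac34;1,1;256\lambda)$, which has maximally unipotent monodromy at $\lambda=0$.

For every $\psi$, the function $\lambda$ has a zero of order $d$ at $\sigma=0$. So Theorem \ref{thm:K3} applies to $\cQ_{d,\psi}$ with $b_0=0$. Lemma \ref{lem:dominant} gives the result for $X_{d,\psi}$.
\end{proof}

\begin{remark}
The proof shows that infinite rank is already attained by curves on the surfaces $x_1x_2x_3x_4=\sigma x_5^4$ in $X_{d,\psi}$. Here $\sigma$ runs through a sequence of algebraic numbers tending to $0$, at which the mirror quartic has Picard number $20$.
\end{remark}

\section{Products with an elliptic curve}\label{sec:products}

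\subsection{Elliptic surfaces}
In this section the elliptic curve need not have complex multiplication.

\begin{theorem}[infinite rank for elliptic surfaces]\label{thm:elliptic}
Let $S\to B$ be a smooth projective surface with a non-isotrivial genus one fibration, and let $\omega_S\neq0$ be a holomorphic 2-form on $S$, all defined over $\Qbar$. Let $E$ be an elliptic curve over $\Qbar$ with a holomorphic 1-form $\omega_E\neq0$. Then
$$
\dim_\bQ\cW(S\times E,\,\omega_S\wedge\omega_E)=\infty.
$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem:dominant} we may make a finite base change. So we may assume that the generic fiber has a level four structure and a Weierstrass equation $\mathsf y^2=4\mathsf x^3-g_2\mathsf x-g_3$ over $\Qbar(B)$. The function $j$ is not constant. Let $U$ be a half plane covering a punctured neighborhood of one of its poles.

The period lattice of $\dd\mathsf x/\mathsf y$ is
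$$
2\pi(12g_2)^{-1/4}\,\varpi\cdot(\bZ+\bZ\tau),
$$
and $\omega_S$ is a multiple of $(\dd\mathsf x/\mathsf y)\wedge\dd j$ by an element of $\Qbar(B)$. Hence there is a basis $\gamma_0,\gamma_1$ of the first homology of the fibers over $U$ such that
$$
\int_{\gamma_r}\omega_S=C_0\,f(\tau)\,\tau^r\,\dd\tau\qquad(r=0,1).
$$
Here $C_0\in\bC^*$, and $f/\varpi^3$ is nonzero and algebraic over $\Qbar(j)$. The integral in Definition \ref{def:cusp} is a constant multiple of $\int_S\omega_S\wedge\bar\omega_S$. So $f$ is an algebraic cusp form of weight three.

Rescale $\omega_E$ so that it has periods $1$ and $\tau_0\in\bH$ on a basis $\beta_0,\beta_1$ of $H_1(E;\bZ)$. Then $j(\tau_0)\in\Qbar$. For the fibration $S\times E\to B$, the local system $T=H_1(S_t;\bQ)\otimes H_1(E;\bQ)$ has no nonzero coinvariants. The class
$$
\gamma_1\otimes\beta_0-n\,\gamma_0\otimes\beta_1
$$
has period proportional to $\tau-n\tau_0$ against the holomorphic 2-form of the fiber. So it is a Hodge class at $\tau=n\tau_0$.

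Take $(a,b)=(1,0)$. Lemma \ref{lem:tube} gives
$$
C_0\,I_f(n\tau_0)-C_0\int_{\ii\infty}^{\tau_1}f(\tau)(\tau-n\tau_0)\,\dd\tau\ \in\ \cW(S\times E,\,\omega_S\wedge\omega_E)+\cC.
$$
The second term stays in a $\bQ$-vector space of dimension at most two, and we conclude by Corollary \ref{cor:span}.
\end{proof}

\subsection{Threefolds with trivial canonical bundle}

\begin{proof}[Proof of Theorem \ref{thm:product}]
(1) Chen-Gounelas \cite{CG} proved that every complex projective K3 surface $S$ is covered by a non-isotrivial family of curves of geometric genus one. So there is a smooth projective surface $S'$ with a non-isotrivial genus one fibration and a dominant morphism $S'\to S$. Since $S$ is defined over $\Qbar$, we can spread out these data and specialize them to $\Qbar$. Apply Theorem \ref{thm:elliptic} to $S'$ and the pullback of the 2-form of $S$. Then apply Lemma \ref{lem:dominant} to $S'\times E\dashrightarrow X$.

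(2) By the Beauville-Bogomolov decomposition \cite{Be}, $X$ has a finite \'{e}tale cover which is either a product of a K3 surface and an elliptic curve, or an abelian threefold $A$. The cover and its factors are defined over $\Qbar$. The first case follows from (1).

In the second case we may assume that $A\to X$ is Galois. If $A$ is simple, every automorphism of the variety $A$ other than a translation has a fixed point. Then the Galois group consists of translations, and $X$ is a simple abelian threefold, which we have excluded.

So $A$ is isogenous over $\Qbar$ to $A'\times E$, where $A'$ is an abelian surface. Let $S$ be the Kummer K3 surface of $A'$. Then $A'\times E$ admits dominant rational maps to both $S\times E$ and $X$. The result follows from (1) and Lemma \ref{lem:dominant}.
\end{proof}

\begin{thebibliography}{DHNT}

\bibitem[AL]{AL} K. Aleshkin and C.-C. M. Liu,
``Open/closed correspondence and extended LG/CY correspondence for quintic threefolds,''
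arXiv preprint, September 2023.

\bibitem[An89]{An89} Y. Andr\'{e},
\emph{$G$-functions and geometry},
Aspects of Mathematics E13, Vieweg, Braunschweig, 1989.

\bibitem[An96]{An96} Y. Andr\'{e},
``$G$-fonctions et transcendance,''
J. Reine Angew. Math. {\bf 476} (1996), 95--125.

\bibitem[BDGP]{BDGP} K. Barr\'{e}-Sirieix, G. Diaz, F. Gramain, and G. Philibert,
``Une preuve de la conjecture de Mahler-Manin,''
Invent. Math. {\bf 124} (1996), 1--9.

\bibitem[Be]{Be} A. Beauville,
``Vari\'{e}t\'{e}s k\"{a}hleriennes dont la premi\`{e}re classe de Chern est nulle,''
J. Differential Geom. {\bf 18} (1983), 755--782.

\bibitem[BDLP]{BDLP} M. Bertolini, H. Darmon, D. Lilienfeldt, and K. Prasanna,
``Generalised Heegner cycles and the complex Abel-Jacobi map,''
Math. Z. {\bf 298} (2021), 385--418.

\bibitem[BB]{BB} D. Bertrand and F. Beukers,
``\'{E}quations diff\'{e}rentielles lin\'{e}aires et majorations de multiplicit\'{e}s,''
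Ann. Sci. \'{E}cole Norm. Sup. (4) {\bf 18} (1985), 181--192.

\bibitem[Bl]{Bl} S. Bloch,
``Algebraic cycles and values of $L$-functions,''
J. Reine Angew. Math. {\bf 350} (1984), 94--108.

\bibitem[Bo]{Bo} E. Bombieri,
``On $G$-functions,''
Recent progress in analytic number theory, Vol. 2, 1--67, Academic Press, London, 1981.

\bibitem[BG]{BG} E. Bombieri and W. Gubler,
\emph{Heights in Diophantine geometry},
Cambridge University Press, Cambridge, 2006.

\bibitem[CG]{CG} X. Chen and F. Gounelas,
``Curves of maximal moduli on K3 surfaces,''
Forum Math. Sigma {\bf 10} (2022), Paper No. e36.

\bibitem[CC]{CC} D. V. Chudnovsky and G. V. Chudnovsky,
``Applications of Pad\'{e} approximations to Diophantine inequalities in values of $G$-functions,''
Lecture Notes in Math. {\bf 1135}, 9--51, Springer, Berlin, 1985.

\bibitem[Cl]{Cl} H. Clemens,
``Homological equivalence, modulo algebraic equivalence, is not finitely generated,''
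Publ. Math. Inst. Hautes \'{E}tudes Sci. {\bf 58} (1983), 19--38.

\bibitem[Do]{Do} I. Dolgachev,
``Mirror symmetry for lattice polarized K3 surfaces,''
J. Math. Sci. {\bf 81} (1996), 2599--2630.

\bibitem[DHNT]{DHNT} C. Doran, A. Harder, A. Novoseltsev, and A. Thompson,
``Calabi-Yau threefolds fibred by mirror quartic K3 surfaces,''
Adv. Math. {\bf 298} (2016), 369--392.

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto, and F. Sullivan,
\emph{An introduction to $G$-functions},
Ann. of Math. Studies {\bf 133}, Princeton University Press, Princeton, 1994.

\bibitem[Fa]{Fa} G. Faltings,
``Endlichkeitss\"{a}tze f\"{u}r abelsche Variet\"{a}ten \"{u}ber Zahlk\"{o}rpern,''
Invent. Math. {\bf 73} (1983), 349--366.

\bibitem[Gr]{Gr} P. Griffiths,
``On the periods of certain rational integrals I, II,''
Ann. of Math. (2) {\bf 90} (1969), 460--541.

\bibitem[Li]{Li} D. Lilienfeldt,
``Heegner cycles in Griffiths groups of Kuga-Sato varieties,''
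arXiv:2107.06731.

\bibitem[Ma]{Ma} D. Masser,
\emph{Elliptic functions and transcendence},
Lecture Notes in Math. {\bf 437}, Springer, Berlin, 1975.

\bibitem[MW]{MW} D. R. Morrison and J. Walcher,
``D-branes and normal functions,''
Adv. Theor. Math. Phys. {\bf 13} (2009), 553--598.

\bibitem[PSW]{PSW} R. Pandharipande, J. Solomon, and J. Walcher,
``Disk enumeration on the quintic 3-fold,''
J. Amer. Math. Soc. {\bf 21} (2008), 1169--1209.

\bibitem[Sc]{Sc} C. Schoen,
``Complex multiplication cycles on elliptic modular threefolds,''
Duke Math. J. {\bf 53} (1986), 771--794.

\bibitem[SS]{SS} A. Shnidman and N. Sweeting,
``Nonvanishing of modified diagonal classes via semistable reduction,''
arXiv:2612.00336.

\bibitem[Si]{Si} J. H. Silverman,
``Heights and elliptic curves,''
Arithmetic geometry, 253--265, Springer, New York, 1986.

\bibitem[Vo00]{Vo00} C. Voisin,
``The Griffiths group of a general Calabi-Yau threefold is not finitely generated,''
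Duke Math. J. {\bf 102} (2000), 151--186.

\bibitem[Vo02]{Vo02} C. Voisin,
\emph{Hodge theory and complex algebraic geometry I},
Cambridge University Press, Cambridge, 2002.

\bibitem[Wa]{Wa} J. Walcher,
``Opening mirror symmetry on the quintic,''
Comm. Math. Phys. {\bf 276} (2007), 671--689.

\end{thebibliography}
\end{document}
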